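\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{ques*}{Question}
\theoremstyle{definition}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\La}{\Lambda}
\newcommand{\x}{\mathbf{x}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\Rm}{\mathcal{R}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\title{Nonnegative curvature and Morse functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a closed $n$-manifold with sectional curvature at least $-1$ and diameter at most $D$ carries a Morse function with at most $n^{Cn}e^{(n-1)D}$ critical points, where $C$ is an absolute constant. In particular, a manifold of (almost) nonnegative curvature is built from at most $n^{Cn}$ handles. The torus shows that this is optimal up to the factor $\log n$ in the exponent.

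The result is a special case of an approximation theorem for semiconcave functions which is uniform under collapse.
\end{abstract}

\maketitle

\section*{Introduction}

A closed manifold of nonnegative sectional curvature is expected to have very little topology. Bott's conjecture predicts that it is rationally elliptic if it is simply connected, and an elliptic $n$-manifold has total rational Betti number at most $2^n$ (see \cite{FHT}). Gromov asked whether this bound, which the torus attains, holds for all nonnegatively curved manifolds (see \cite{Wi}). Amann and Kennard \cite{AK} showed how much more follows from ellipticity when the curvature is positive and a large torus acts. For instance, they bound the Euler characteristic linearly in $n$. Counterexamples to two other conjectures studied there, those of Hopf and Wilhelm, have recently been announced \cite{GFL,LP}. Bott's conjecture and Gromov's question remain open.

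In this article we assume neither ellipticity nor symmetry. The basic result in this generality is Gromov's theorem \cite{Gr}, which bounds the total Betti number in terms of the dimension, a lower curvature bound and the diameter. His constant is doubly exponential in $n$, and Abresch \cite{Ab} lowered it to $\exp(O(n^3))$. Weiss \cite{We} showed that the same argument bounds the number of cells of a complex dominating the manifold.

A finer measure of size is the least number of critical points of a Morse function, that is, the number of handles needed to build the manifold (see \cite{MTW}). For simply connected manifolds of dimension at least six it is determined by homology \cite{Sm}. In general neither homology nor domination is known to control it. We bound it directly.

\begin{main}\label{A}
There is an absolute constant $C$ with the following property. Every closed $n$-manifold with $\sec\geq-1$ and diameter at most $D$ carries a Morse function with at most $n^{Cn}e^{(n-1)D}$ critical points.
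\end{main}

There is no assumption on the volume or on the fundamental group, and dimension four is included.

\begin{maincor}\label{B}
A closed $n$-manifold $M$ of nonnegative or almost nonnegative curvature has a handle decomposition with at most $n^{Cn}$ handles. Hence $n^{Cn}$ bounds its total Betti number over every field, the number $|\chi(M)|$, and the number of generators and relations in some presentation of $\pi_1(M)$.
\end{maincor}

The torus needs $2^n$ handles. So the logarithm of the optimal bound lies between $n\log 2$ and $Cn\log n$. We do not reach Gromov's $2^n$, nor any bound of the form $C^n$. Our constant $C$ is very large, so that for Betti numbers the corollary improves on \cite{Ab} only in high dimensions.

Theorem \ref{A} is the case $f=0$ of the following statement. It says that a function whose Hessian is bounded from above is close to a Morse function with few critical points, however collapsed the manifold may be.

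\begin{main}\label{C}
Let $M^n$ be closed with $\sec\geq-1$, let $f$ be a smooth function with $\Hess f\leq1$, and let $0<\delta\leq1$. Suppose that $N$ balls of radius $\delta$ cover $\{|\nabla f|\leq\delta\}$. Then there is a Morse function $F$ with
\[
|F-f|\leq\delta^2,\qquad |\nabla F-\nabla f|\leq\delta
\]
which has at most $n^{Cn}N$ critical points.
\end{main}

The proof uses no Mayer--Vietoris argument. We add to $f$ a random combination $\sum\theta_\alpha g_\alpha$ of truncated distance functions and estimate the expected number of critical points. Suppose that the $g_\alpha$ are coordinates near a critical point $q$. Then, for large $\kappa$, the upper bound on the Hessian implies that $\theta+\kappa g(q)$ determines $\theta$ and $q$. This is Minty's parametrization of a monotone operator \cite{Mi}. It is related to the use of outer parallel bodies to count normals of a convex body \cite{Hu}.

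Under collapse no system of coordinates works at all scales. We deal with this in three steps. First, each point sees only polynomially many scales at which new functions are needed. The inequality behind this is the one that bounds the number of extremal points of an Alexandrov space by $2^n$, following Danzer--Gr\"unbaum and Perelman (see \cite{DG,Le}). Second, at such a scale we draw new functions from a Gibbs measure of the function built so far. This choice is stable under small changes of $\theta$, as in the exponential mechanism of \cite{MT}. Third, the ambiguities left at different scales occupy almost orthogonal subspaces of a single tangent space. This last step is a quantitative relative of Gromov's lemma on critical points of distance functions \cite{Gr}.

\vspace{3mm}
\textbf{Throughout, manifolds are closed, connected and of dimension $n\geq2$. Balls are closed. The letter $C$ denotes absolute constants.}
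\vspace{3mm}

\noindent\textbf{Structure of the article.} Section \ref{s1} collects the tools. In Section \ref{s2} we single out the scales that matter, and in Section \ref{s3} we construct the random function. Section \ref{s4} sorts its critical points into a tree, and Section \ref{s5} bounds the branching of this tree. The theorems are proved in Section \ref{s6}.

\section{Preliminaries}\label{s1}

Put $\La=(C_0n)^{10}$, where $C_0$ is a large absolute integer, and put $r_j=\La^{-j}$ for $j\in\mathbb Z$. We use freely that any absolute multiple of $n^4(\log\La)^3$ is smaller than $\La^{1/2}$. The exponents of $\La$ below are not optimized.

Until Section \ref{s6} we assume $\sec\geq-\La^{-2}$ and $\Hess f\leq1$. We write $d_x$ for the distance from $x$, and $\log_zx$ for the initial vector of a minimal geodesic $[0,1]\to M$ from $z$ to $x$. The \emph{contraction} towards $z$ with ratio $t\in[0,1]$ is the map $x\mapsto\exp_z(t\log_zx)$. Upper Hessian bounds for nonsmooth functions are meant in the barrier sense.

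\begin{lemma}\label{comp}
The following hold on $B(z,3)$.
\begin{enumerate}
\item $\Hess d_z^2\leq3$.
\item We have $d(x,y)\leq(1+\La^{-1})|\log_zx-\log_zy|$, and the contraction with ratio $t$ multiplies distances by at least $(1-\La^{-1})t$. In particular, for $s\leq r\leq3$ an $s$-separated subset of $B(z,r)$ has at most $(4r/s)^n$ points.
\item Off the cut locus of $z$, the contraction with ratio $1-1/n$ is injective and has Jacobian at least $1/5$.
\item If $\ell=d(z,y)$ and $x_t$ is the image of $x$ under the contraction with ratio $t$, then
\[
d(x_t,y)^2-d(x_t,z)^2\geq\ell^2-2t\big(\ell^2+|d(x,z)^2-d(x,y)^2|\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Items (1) and (3) are the Hessian and Bishop comparison theorems. On a ball of radius $3$, the exponential map of the plane of curvature $-k^2=-\La^{-2}$ is expanding and $(1+\La^{-1})$-Lipschitz. So Toponogov's theorem gives (2).

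For (4) put $L=d(x,z)$ and $L'=d(x,y)$, and let $\varphi$ be the comparison angle at $z$. Toponogov's theorem gives $d(x_t,y)^2\geq t^2L^2+\ell^2-2tL\ell\cos\varphi$. Moreover,
\[
\sinh(kL)\sinh(k\ell)\cos\varphi=\cosh(kL)(\cosh(k\ell)-1)+\cosh(kL)-\cosh(kL'),
\]
and the right side is at most $k^2(\ell^2+|L^2-L'^2|)$. Thus $L\ell\cos\varphi\leq\ell^2+|L^2-L'^2|$.
\end{proof}

Let $\Sm$ be the Riemannian convolution of Greene and Wu \cite{GW} with radius $\varepsilon$. It is linear and fixes constants. The function $\Sm u$ is smooth, and $\Sm u(y)$ depends only on $u|_{B(y,\varepsilon)}$. As $\varepsilon\to0$ we have $\Sm u\to u$, with derivatives where $u$ is smooth. Local Lipschitz constants and upper Hessian bounds increase only by $o(1)$, uniformly on families in which these quantities are bounded.

The cut locus is closed in $M\times M$ and its slices have measure zero. Hence the slices of its small neighbourhoods have uniformly small measure, and
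\begin{equation}\label{L1}
\sup_q\int_M|\nabla\Sm d_p^2(q)+2\log_qp|\,dp\longrightarrow0\qquad(\varepsilon\to0).
\end{equation}

We need covers of polynomial multiplicity. The construction is the standard one from the theory of metric embeddings \cite{CKR,GKL}.

\begin{lemma}\label{cover}
Let $r\leq1$ and $s=r/\La$. There is a finite family of sets of diameter at most $r$ such that every ball of radius $2s$ lies in one of them, and every ball of radius $6s$ meets at most $C(n\log\La)^2$ of them.
\end{lemma}

\begin{proof}
Let $Z\subset M$ be a maximal $s$-separated set. Put $T=\lceil3n\log_2\La\rceil$ and $\rho_t=r/4+40st$ for integers $0\leq t<T$. For each $t$ take $T$ independent copies of the following random partition. Give the points of $Z$ independent uniform labels in $[0,1]$, and assign $y\in M$ to the point of $Z\cap B(y,\rho_t)$ with the smallest label. The parts have diameter at most $r$.

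Let $z\in Z$. The ball $B(z,r)$ contains at most $(4\La)^n<2^T$ points of $Z$. So for some $t$ the ball $B(z,\rho_t+20s)$ contains at most twice as many of them as $B(z,\rho_t-20s)$. With probability at least $1/2$ the smallest label in the larger ball lies in the smaller one, and then $B(z,20s)$ lies in one part. Thus $B(z,20s)$ is cut by all $T^2$ partitions with probability at most $\La^{-3n}$. This event depends only on the labels in $B(z,r/2)$. By the Lov\'asz local lemma \cite{AS} we can avoid all these events at once. Now replace each part $P$ by $\{y: B(y,12s)\subset P\}$. A ball of radius $6s$ meets at most one such set from each partition.
\end{proof}

\section{Active scales}\label{s2}

Put $A=\La^{64}$ and $\eta_m=A^{-3}(1-5/\La)^m$ for integers $m\geq0$. Let $H_m(z)$ be the supremum of all $R\in(0,1]$ such that $B(z,R)$ contains an $\eta_mR$-separated set of at least $(3/2)^m$ points. Put $H_m(z)=0$ if there is no such $R$. Define
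\[
h_m(z)=\sup_y\big(H_m(y)-\La\,d(y,z)\big).
\]
Then $h_0=1$, $0\leq H_m\leq h_m\leq1$, and $h_m$ is $\La$-Lipschitz. If $H_m(z)>0$, then $(3/2)^m\leq(4/\eta_m)^n$. So $h_m=0$ unless $m\leq10^3n\log\La$.

Suppose that $h_m(c)>R>0$. Contracting a suitable separated set towards $c$, we obtain a $(1-2/\La)\eta_mR$-separated subset of $B(c,R)$ with at least $(3/2)^m$ points. We call such a set an \emph{$m$-pool} in $B(c,R)$. It has at most $\La^{193n}$ points.

The next lemma says that two points which a pool cannot tell apart give rise to a larger pool at a smaller scale.

\begin{lemma}\label{double}
Let $X$ be an $m$-pool in $B(c,R)$, and let $a,b\in B(c,R/\La)$ have distance $0<\ell\leq R/(8A)$. If
\[
|d(x,a)^2-d(x,b)^2|\leq R\ell/(8A)
\]
for at least three quarters of the points $x\in X$, then $h_{m+1}(a)\geq A\ell$.
\end{lemma}

\begin{proof}
Contract these points with ratio $A\ell/R$, once towards $a$ and once towards $b$. The two resulting sets $X_a$ and $X_b$ lie in $B(a,R')$, where $R'=(1+2/\La)A\ell$. Each is $\eta_{m+1}R'$-separated by Lemma \ref{comp}(2).

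By Lemma \ref{comp}(4), the function $d_b^2-d_a^2$ is at least $\ell^2/2$ on $X_a$ and at most $-\ell^2/2$ on $X_b$. It is $5A\ell$-Lipschitz on $B(a,R')$. So the two sets have distance at least $\ell/(5A)\geq\eta_{m+1}R'$. Their union has at least $(3/2)^{m+1}$ points.
\end{proof}

We call an integer $i\geq2$ an \emph{active level} at $z$ if
\[
r_{i-2}\leq h_m(z)\leq r_{i-300n}\quad\text{for some }m.
\]
Fix a large integer $J$, specified in Section \ref{s3}. For $2\leq i\leq J$ take the family of Lemma \ref{cover} with $r=r_i$. A member $U$ is a \emph{cell of level $i$} if $i$ is active at some point of $U$, or if $i=J$ and $U$ is nonempty. Its \emph{support} is its $r_{i+1}$-neighbourhood. Fix a point $c_U\in U$ and put $B_U=B(c_U,r_{i-1})$.

If $i<J$ is active at $q$, or if $i=J$, then some cell of level $i$ contains $B(q,2r_{i+1})$. We denote the first such cell, in a fixed enumeration, by $U_i(q)$.

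\begin{lemma}\label{mult}
For every $z$ there are at most $\La^{1/2}$ pairs $(i,U)$ such that $U$ is a cell of level $i$ meeting $B(z,6r_{i+1})$.
\end{lemma}

\begin{proof}
If $i<J$ occurs, then $r_{i-2}/2\leq h_m(z)\leq2r_{i-300n}$ for some $m$, by the Lipschitz bound. So at most $Cn^2\log\La$ levels occur. Each contributes at most $C(n\log\La)^2$ cells.
\end{proof}

\section{A random semiconcave function}\label{s3}

Let $U$ be a cell of level $i$. Call a function $u$ \emph{admissible} for $U$ if on $B(c_U,3r_i)$ it is $5/2$-Lipschitz and satisfies $\Hess u\leq1/r_i$. Its \emph{bump} is
\[
\beta_U[u]=\Sm\min\big\{0,\ u-u(c_U)-4r_i+100\La^2d(\cdot,U)^2/r_i\big\},
\]
where the minimum is replaced by $0$ outside the support of $U$. The minimum equals its second entry on $U$, and it vanishes where $d(\cdot,U)\geq r_{i+1}/2$. So for small $\varepsilon$ the bump $\beta=\beta_U[u]$ vanishes outside the support of $U$, and
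\begin{equation}\label{bump}
|\beta|\leq10r_i,\qquad|\nabla\beta|\leq110\La,\qquad\Hess\beta\leq400\La^2/r_i.
\end{equation}
Moreover, $\Sm u$ is $3$-Lipschitz on $U$. If $U=U_i(q)$, then $\beta-\Sm u$ is constant on $B(q,r_{i+1})$.

For a cell $V$ of level $k$ and $p\in B_V$, put
\[
u_{V,p}=d_p^2/r_{k-1},\qquad g_{V,p}=\Sm u_{V,p}.
\]
The function $u_{V,p}$ is admissible for $V$, and for every cell of level at least $k+3$ that meets $V$.

Choose $J\geq62$ so large that, for every cell $U$ of level $J$, normal coordinates at $c_U$ are admissible and $3/2$-bi-Lipschitz on $B(c_U,3r_J)$. The radius $\varepsilon$ is chosen last and as small as needed. In particular, the smoothed coordinates are $2$-bi-Lipschitz on $U$.

A \emph{term} $\alpha$ of a cell $U$ consists of an admissible function $u_\alpha$, an \emph{amplitude} $\rho_\alpha$ and a \emph{weight} $\theta_\alpha\in[1,2)$. We write $g_\alpha=\Sm u_\alpha$ and $\beta_\alpha=\beta_U[u_\alpha]$. The term contributes $\theta_\alpha\rho_\alpha\beta_\alpha$. The weights are independent and uniformly distributed.

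We now define $F$ as $f$ plus the contributions of all cells, by induction on the level. Let $F^{\leq k}$ denote $f$ plus the contributions of the cells of level at most $k$. A cell $U$ of level $i<J$ contributes the following.

\begin{description}
\item[Pool terms] For each $m$ with $h_m(c_U)>r_{i-1}$, fix an $m$-pool in $B_U$. For each of its points $p$ take a term with function $u_{U,p}$ and amplitude $r_{i+200n}$.
\item[The average] Let $\mu_U$ be the probability measure on $B_U$ with density proportional to
\[
\exp\big(F^{\leq i-3}/(\La^{200}r_i^2)\big).
\]
Add the function $r_i\int\beta_U[u_{U,p}]\,d\mu_U(p)$.
\item[Sample terms] For each cell $V$ of level at most $i-3$ that meets $U$, draw $\La^{26}$ independent points $p$ from $\mu_V$. For each of them take a term with function $u_{V,p}$ and amplitude $r_{i+27}$.
\end{description}
A cell of level $J$ contributes $n$ \emph{coordinate terms}. Their functions are the normal coordinates at $c_U$, and their amplitude is $r_{J+2}$.

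We condition the samples of $U$ on the following event, in which $r=r_{i+60}$. For each $V$ as above and all $y,y'\in U$ with $d(y,y')\leq2r$,
\begin{equation}\label{rep}
\int|g_{V,p}(y)-g_{V,p}(y')|\,d\mu_V(p)\leq\max_{p\text{ sampled}}|g_{V,p}(y)-g_{V,p}(y')|+\La^{-25}r.
\end{equation}
This event has probability at least $1-\La^{-3}$. Indeed, it suffices to check the inequality with error $\La^{-25}r/2$ on pairs at distance at most $3r$ in a $\La^{-27}r$-net of $U$. The net has at most $(4\La^{87})^n$ points. For such a pair the integrand is at most $9r$, so it is at least its mean minus $\La^{-25}r/2$ on a set of measure at least $\La^{-25}/18$. The sample misses this set with probability at most $e^{-\La/18}$. Finally, there are at most $\La^{1/2}$ cells $V$.

Thus $F$ is a smooth function depending on the weights $\theta$ and the samples $\x$. Given $\theta$, the samples have a density
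\[
\pi(\x\mid\theta)=\prod_U\pi_U.
\]
Here $\pi_U$ is the density of the samples of $U$, given $\theta$ and the samples of lower level. The densities of the $\mu_V$ are bounded independently of $\varepsilon$, $\theta$ and $\x$, so \eqref{L1} applies to these measures as well.

Write $F=\sum\lambda\beta$ with coefficients $\lambda>0$. Here $f$ counts as one summand, and the averages are read as integrals. The coefficients of a cell of level $i$ add up to at most $2r_i$. So \eqref{bump} and Lemma \ref{mult} give
\begin{equation}\label{tail}
|F-f|\leq1,\qquad|\nabla(F-F^{\leq i-1})|\leq\La^2r_i\quad(i\geq2).
\end{equation}
They also show that $\sum\lambda\max\{0,\Hess\beta(e,e)\}\leq\La^3$ for every unit vector $e$.

Let $c\colon[0,1]\to M$ be a geodesic of length $d$, and let $s\in[0,1]$. Let $\Rm(\beta)$ be either of the two remainders
\[
\beta(c(1))-\beta(c(0))-\langle\nabla\beta,c'(0)\rangle,\qquad(1-s)\beta(c(0))+s\beta(c(1))-\beta(c(s)).
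\]
Each is the integral of $\Hess\beta(c',c')$ against a nonnegative weight of mass at most $1/2$. So the positive parts of the numbers $\lambda\Rm(\beta)$ add up to at most $\La^3d^2/2$. Hence
\begin{equation}\label{taylor}
\Rm(F)\leq\La^3d^2/2,\qquad\sum\lambda|\Rm(\beta)|\leq-\Rm(F)+\La^3d^2.
\end{equation}
In words, if $F$ is almost affine along a geodesic, then so is each of its summands.

The averages and the samples depend on $\theta$, but only weakly.

\begin{lemma}\label{stable}
Let $(\theta,\x)$ and $(\tilde\theta,\tilde\x)$ be two parameters, and put $\sigma=\sum_\alpha\rho_\alpha|\theta_\alpha-\tilde\theta_\alpha|$. Let $\Omega_2\supset\dots\supset\Omega_k$ be subsets of $M$. Suppose that every cell $V$ of level $i\leq k$ whose support meets $\Omega_i$ has the same samples for both parameters, and satisfies $B_V\subset\Omega_{i-3}$ if $i\geq5$.

Then for such $V$ the densities of $\mu_V$ and $\tilde\mu_V$ differ by a factor of at most $\exp(\La^{-190}\sigma/r_i)$. On $\Omega_k$, the sums of the averages of level at most $k$ in $F$ and in $\tilde F$ differ by a function with gradient at most $\La^{-190}\sigma$.
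\end{lemma}

\begin{proof}
We prove at the same time, by induction on $i$, that $|\nabla(F^{\leq i}-\tilde F^{\leq i})|\leq\La^2\sigma$ on $\Omega_i$. Let $V$ be as in the statement. By induction, the difference of the exponents defining $\mu_V$ and $\tilde\mu_V$ oscillates on $B_V$ by at most $2\La^{-197}\sigma/r_i$. This number bounds the logarithm of the ratio of the densities, and also their $L^1$-distance. So on $\Omega_i$ the averages contribute at most $\La^{1/2}\cdot110\La\cdot2\La^{-197}\sigma$ to the gradient. The terms contribute at most $110\La\sigma$.
\end{proof}

\section{Comparing critical points}\label{s4}

\subsection*{Lists and selected terms}
For each pool choose a \emph{list} of $\La^{300}$ of its terms, independently and uniformly. The lists have no influence on $F$. Given $q$, write $\xi_\alpha=\nabla g_\alpha(q)$. Call $q$ \emph{good} if, for every pool of every cell $U_i(q)$ and all $v\in T_qM$,
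\begin{equation}\label{good}
\operatorname*{mean}_{\text{pool}}\,\langle\xi_\alpha,v\rangle^2\leq\operatorname*{mean}_{\text{list}}\,\langle\xi_\alpha,v\rangle^2+\La^{-140}|v|^2.
\end{equation}
The two quadratic forms differ by a matrix whose squared Hilbert--Schmidt norm has expectation at most $81\La^{-300}$. At most $\La$ pools are involved. So each fixed $q$ is good with probability at least $1/2$. \emph{We fix the lists until Section \ref{s6}.}

A \emph{configuration} is a triple $\gamma=(\theta,\x,q)$ such that $\pi(\x\mid\theta)>0$ and $q$ is a good critical point of $F$. Its \emph{candidates} are the listed pool terms and the sample terms of the cells $U_i(q)$ that have amplitude at least $r_{J+2}$. There are at most $\La^{302}$ of them.

Go through the candidates by decreasing amplitude, breaking ties in a fixed way. \emph{Select} $\alpha$ if $\xi_\alpha^TQ^{-1}\xi_\alpha>\La$, where $Q$ is $\La^{-140}\operatorname{Id}$ plus the sum of $\xi\xi^T$ over the candidates selected before. Each selection multiplies $\det Q$ by more than $\La$, and the eigenvalues of $Q$ stay in $[\La^{-140},\La^{303}]$. So at most $443n$ candidates are selected. (This determinant argument is standard; see \cite{DHK}.) If $\alpha$ is not selected, then
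\begin{equation}\label{span}
\langle\xi_\alpha,v\rangle^2\leq\La\,v^TQv\quad\text{for all }v.
\end{equation}
We also select the $n$ coordinate terms of $U_J(q)$. In all, at most $444n$ terms are selected.

Put $\kappa=\La^{150}$. The \emph{shifted weights} $\theta'$ of $\gamma$ are defined by $\theta'_\alpha=\theta_\alpha$ if $\alpha$ is not selected, and by
\begin{equation}\label{shift}
\theta'_\alpha=\theta_\alpha+\kappa g_\alpha(q)/\rho_\alpha-k_\alpha\in[1,2),\qquad k_\alpha\in\mathbb Z,
\end{equation}
if $\alpha$ is selected.

\subsection*{The tree}
Fix $\theta'$, and consider all configurations with these shifted weights. Suppose that $N_*$ unit balls cover the critical points of all the functions $F$. We split the configurations into $N_*$ classes accordingly, and refine the classes in stages $j=0,\dots,J+2$.

At the start of stage $j$, a class has a centre $z_j$, and the points $q$ of its members lie in $B(z_j,r_j)$. A cell of level $i$ is \emph{relevant} to the class if its support meets
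\[
\Omega_i=B(z_{i+2},2r_{i+1}),
\]
where $z_{i+2}$ is the centre at stage $i+2$. Stage $j$ has three steps.
\begin{enumerate}
\item[(i)] Split the class according to the samples of the relevant cells of level $j-2$.
\item[(ii)] Split each piece according to which terms of amplitude $r_j$ are selected, and according to their integers $k_\alpha$.
\item[(iii)] If $j\leq J+1$, choose a maximal $r_{j+1}$-separated set $Y_j$ among the points $q$ of the members of a piece. Split the piece according to a nearest point of $Y_j$, which becomes the centre $z_{j+1}$. Put $N_j=|Y_j|$.
\end{enumerate}
The nonempty classes left after stage $J+2$ are called \emph{final}.

Since all later centres lie in $B(z_j,r_j)$, the sets $\Omega_i$ decrease. A relevant cell $V$ of level $i\geq5$ has $B_V\subset\Omega_{i-3}$, and every cell from which it draws samples is relevant. So Lemma \ref{stable} applies to any two members of a class, up to the last level whose samples have been fixed. The cells $U_i(q)$ of a member are relevant. By Lemma \ref{mult}, at most $\La^{1/2}$ cells are relevant along any branch of the tree.

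Let $\gamma$ and $\tilde\gamma$ be members of one class at stage $j$. Put
\[
a_\alpha=\rho_\alpha(\theta_\alpha-\tilde\theta_\alpha),\qquad b_\alpha=g_\alpha(\tilde q)-g_\alpha(q).
\]
If the selection of $\alpha$ and the integer $k_\alpha$ have already been fixed, then \eqref{shift} gives $a_\alpha=\kappa b_\alpha$, and $|b_\alpha|\leq6r_j$. All other weights agree, except for at most $888n$ terms of amplitude at most $r_j$. In the notation of Lemma \ref{stable} we thus have
\begin{equation}\label{sigma}
\sigma\leq\La^{151}r_j.
\end{equation}

\begin{lemma}\label{pair}
Let $\gamma$ and $\tilde\gamma$ lie in one class after step {\rm(ii)} of a stage $62\leq j\leq J+1$. Put $v=\log_q\tilde q$.
\begin{enumerate}
\item We have $F(q)-F(\tilde q)\leq8\La^3r_j^2$. Every term of a cell $U_i(q)$ with $i\leq j-2$ satisfies
\[
|b_\alpha-\langle\xi_\alpha,v\rangle|\leq\La^4r_j^2/\rho_\alpha.
\]
\item If $\alpha$ is a candidate of $\gamma$ with $\rho_\alpha\geq r_j$, then both $|b_\alpha|$ and $|\langle\xi_\alpha,v\rangle|$ are at most $\La^{-69}r_j+\La^5r_j^2/\rho_\alpha$.
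\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$ be the common set of selected terms of amplitude at least $r_j$. Along the geodesic from $q$ to $\tilde q$ we have
\[
F-\tilde F=\kappa\sum_{\alpha\in I}b_\alpha g_\alpha+E.
\]
Up to a constant, $E$ has three parts. The cells of level at least $j-1$ contribute a gradient of at most $2\La^3r_j$, by \eqref{tail}. The remaining terms whose weights differ contribute at most $110\La\cdot888n\,r_{j+1}$. The remaining averages contribute at most $\La^{-39}r_j$, by Lemma \ref{stable} and \eqref{sigma}. So $|\nabla E|\leq3\La^3r_j$. Since $|v|\leq2r_j$, we obtain
\[
\kappa\sum_{\alpha\in I}b_\alpha^2+\big[F(q)-F(\tilde q)\big]+\big[\tilde F(\tilde q)-\tilde F(q)\big]\leq6\La^3r_j^2.
\]
Both points are critical for their functions, so each bracket is at least $-2\La^3r_j^2$ by \eqref{taylor}. This gives the first claim of (1), and also
\[
\Big(\sum_{\alpha\in I}b_\alpha^2\Big)^{1/2}\leq\La^{-73}r_j.
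\]
By \eqref{taylor} again, $\sum\lambda|\Rm(\beta)|\leq\La^4r_j^2$ for the first remainder. This proves the rest of (1).

For (2), consider the candidates selected no later than $\alpha$. They lie in $I$ and have amplitude at least $\rho_\alpha$. So their numbers $\langle\xi,v\rangle$ form a vector of length at most $\La^{-73}r_j+\La^4r_j^2/\rho_\alpha$. Whether or not $\alpha$ is selected, \eqref{span} now gives
\[
|\langle\xi_\alpha,v\rangle|\leq\La^{1/2}\big(2\La^{-70}r_j+\La^{-73}r_j+\La^4r_j^2/\rho_\alpha\big).
\]
Together with (1), this proves (2).
\end{proof}

At the smallest scale we recover Minty's inequality.

\begin{lemma}\label{minty}
Let $\gamma$ and $\tilde\gamma$ be configurations with the same set $I$ of selected terms, the same integers $k_\alpha$, and the same weights outside $I$. Suppose that $d=d(q,\tilde q)\leq2r_{J+2}$. Suppose also that they have the same samples, or that they lie in one final class. Then
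\[
\sum_{\alpha\in I}\rho_\alpha^2(\theta'_\alpha-\tilde\theta'_\alpha)^2\geq\frac14\sum_{\alpha\in I}\rho_\alpha^2(\theta_\alpha-\tilde\theta_\alpha)^2+d^2.
\]
In particular, all members of a final class have the same $\theta$ and the same $q$.
\end{lemma}

\begin{proof}
Regard $a$ and $b$ as vectors indexed by $I$. The left side is $|a-\kappa b|^2$. By \eqref{taylor}, $F-\tilde F$ increases by at most $\La^3d^2$ from $q$ to $\tilde q$. We apply Lemma \ref{stable} with $k=J$, taking $\Omega_i=M$ if the samples agree. It gives
\[
\langle a,b\rangle\leq\La^3d^2+\La^{-189}|a|\,d.
\]
The coordinate terms give $|b|\geq d/2$. Therefore
\[
|a-\kappa b|^2\geq|a|^2-2\La^{153}d^2-2\La^{-39}|a|\,d+\La^{300}d^2/4\geq|a|^2/4+d^2.\qedhere
\]
\end{proof}

\section{The amount of branching}\label{s5}

Fix a member $\gamma=(\theta,\x,q)$ of a final class. The sets $Y_j$ and the numbers $N_j$ now refer to its branch. The function $F$ and the measures $\mu_V$ are those of $\gamma$. Our aim is the following estimate.

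\begin{prop}\label{branch}
We have $\prod_{j=62}^{J+1}N_j\leq\La^{1500(n+1)}$.
\end{prop}

Call a stage $62\leq j\leq J+1$ \emph{branching} if $N_j\geq2$. We first show that such a stage occurs only where cells are available.

\begin{lemma}\label{active}
If $j$ is branching, then the levels $j-2$ and $j-60$ are active at $q$. For all $y\in Y_j$ and every cell $V\ni q$ of level at most $j-63$,
\begin{equation}\label{level}
\int|g_{V,p}(y)-g_{V,p}(q)|\,d\mu_V(p)\leq2\La^{-25}r_j.
\end{equation}
\end{lemma}

\begin{proof}
If $j<300n$, both levels are active because $h_0=1$. Otherwise let $m$ be the largest integer with $h_m(q)\geq r_{j-300n}$, and define $i$ by $r_{i-2}\leq h_m(q)<r_{i-3}$. Then $2\leq i\leq j-300n+2$, and $i$ is active at $q$. By the Lipschitz bound for $h_m$, the cell $U_i(q)$ has an $m$-pool. Its terms have amplitude at least $\La^{75}r_j$.

Choose $y\in Y_j$ with $\ell=d(q,y)\geq r_{j+1}/2$, and put $v=\log_qy$. By Lemma \ref{pair}(2), the listed terms of the pool satisfy $|\langle\xi_\alpha,v\rangle|\leq2\La^{-69}r_j$. By \eqref{good} and Lemma \ref{pair}(1), the root mean square of $g_\alpha(y)-g_\alpha(q)$ over the whole pool is at most $4\La^{-69}r_j$. So, with $R=r_{i-1}$ and $\varepsilon$ small, at least three quarters of the points $p$ of the pool satisfy
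\[
|d(p,y)^2-d(p,q)^2|\leq9\La^{-69}Rr_j\leq R\ell/(8A).
\]
Lemma \ref{double} and the choice of $m$ give
\[
r_{j-62}\leq A\ell\leq h_{m+1}(q)<r_{j-300n}.
\]
Hence both levels are active.

The sample terms of $U_{j-60}(q)$ have amplitude $r_{j-33}$. By Lemma \ref{pair}(2), their functions change by at most $\La^{-27}r_j$ from $q$ to any $y\in Y_j$. Now \eqref{level} follows from \eqref{rep}.
\end{proof}

By Lemma \ref{mult} there are thus at most $\La^{1/2}$ branching stages. Let $j$ be one of them, and put
\[
V=U_{j-2}(q),\qquad\mu=\mu_V,\qquad R=r_{j-3},\qquad\tau=\La^{200}r_{j-2}^2=\La^{198}R^2.
\]
For $x\in B_V$ and $y\in Y_j\cup\{q\}$, let $x_y$ be the image of $x$ under the contraction towards $y$ with ratio $1-1/n$. Since $d(y,c_V)\leq R/\La$, the point $x_y$ lies in $B_V$.

The next lemma says that $\mu$ hardly notices this contraction, and that it lives where $F$ is close to $F(q)$.

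\begin{lemma}\label{gibbs}
The image of $\mu$ under $x\mapsto x_y$ is at most $40\mu$. Moreover,
\[
\int(F(q)-F)_+\,d\mu\leq12n\tau.
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the probability measure on $B_V$ with density proportional to $e^{F/\tau}$. By \eqref{tail}, the function $F-F^{\leq j-5}$ oscillates on $B_V$ by at most $2\La^3R^2$. So $\mu$ and $\nu$ agree up to a factor $2$. By \eqref{taylor} and Lemma \ref{pair}(1),
\begin{equation}\label{flat}
\begin{gathered}
F\leq F(q)+\tau/10\ \text{ on }B_V,\qquad F(y)\geq F(q)-\tau/10,\\
F(x_y)\geq F(x)+(F(y)-F(x))/n-\tau/10.
\end{gathered}
\end{equation}
Hence $F(x_y)\geq F(x)-\tau/2$. By Lemma \ref{comp}(3), the image of $\nu$ is at most $5e^{1/2}\nu$. This proves the first claim.

For $y=q$, the same change of variables gives
\[
1\geq\tfrac15e^{-1/10}\int e^{(F(q)-F)/(n\tau)}\,d\nu.
\]
The second claim follows because $t_+\leq e^t$.
\end{proof}

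Let $x$ have law $\mu$, and let $y,y'$ be uniform in $Y_j$, all three independent. Put
\[
w=(\log_qx_y-\log_qx_{y'})/R,
\]
so that $|w|\leq3$. Define two symmetric operators on $T_qM$ by
\[
K_j=\EE\,ww^T,\qquad G_j=R^{-2}\int(\log_qp)(\log_qp)^T\,d\mu(p).
\]
Lemma \ref{gibbs} gives $K_j\leq160\,G_j$. Let $P_j$ be the orthogonal projection onto the sum of the eigenspaces of $K_j$ with eigenvalue at least $\La^{-12}$, and let $e_j$ be its rank.

\begin{lemma}\label{rank}
We have $N_j\leq\La^{6e_j}$.
\end{lemma}

\begin{proof}
For almost every $x$, the points $x_y$ arise from $Y_j$ by contraction towards $x$ with ratio $1/n$. By Lemma \ref{comp}(2), the vectors $(\log_qx_y)/R$ are therefore $\La^{-5}$-separated.

We have $\EE|w-P_jw|^2\leq n\La^{-12}$. So we can fix such an $x$ and a point $y'$ for which $|w-P_jw|\leq\La^{-5}/4$ holds for at least three quarters of all $y$. The corresponding vectors $P_jw$ are $\La^{-5}/2$-separated and lie in a ball of radius $3$. Hence $\frac34N_j\leq(13\La^5)^{e_j}$. Since $N_j\geq2$, this forces $e_j\geq1$, and the claim follows.
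\end{proof}

\begin{lemma}\label{orth}
If $j'\leq j-250$ are branching stages, then $\tr(P_{j'}P_j)\leq\La^{-3}$.
\end{lemma}

\begin{proof}
Keep the notation above for stage $j$. Put $V'=U_{j'-2}(q)$ and $g_p=g_{V',p}$. Let $\|\cdot\|$ denote the norm of $L^1(\mu_{V'})$ in the variable $p$. The average of $V'$ enters $F$ with coefficient $r_{j'-2}$. On $B(q,4R)$, which contains the geodesics used below, its bumps equal the $g_p$ up to constants.

Apply \eqref{taylor} to the geodesic from $q$ to $x_y$, and then to the geodesic from $x$ to $y$. With \eqref{flat} we obtain
\begin{align*}
r_{j'-2}\,\big\|g_p(x_y)-g_p(q)-\langle\nabla g_p(q),\log_qx_y\rangle\big\|&\leq(F(q)-F(x_y))_++\tau,\\
r_{j'-2}\,\big\|g_p(x_y)-(1-\tfrac1n)g_p(x)-\tfrac1ng_p(y)\big\|&\leq(F(q)-F(x))_++\tau.
\end{align*}
By Lemma \ref{gibbs}, the expectations of the two right sides add up to at most $500n\tau$. Subtract the same relations for $y'$, so that $g_p(q)$ and $g_p(x)$ cancel. By \eqref{level} we have $\|g_p(y)-g_p(y')\|\leq4\La^{-25}r_j$. Also $\tau/r_{j'-2}\leq\La^{-48}r_j$. It follows that
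\[
R\,\EE\|\langle\nabla g_p(q),w\rangle\|\leq5\La^{-25}r_j=5\La^{-28}R.
\]

By \eqref{L1}, the vector $\nabla g_p(q)$ is as close as we like to $-2(\log_qp)/r_{j'-3}$ in $L^1(\mu_{V'})$. So $|\langle\log_qp,w\rangle|/r_{j'-3}$ has mean at most $3\La^{-28}$. This quantity never exceeds $4$. Hence $\tr(G_{j'}K_j)\leq12\La^{-28}$, and $\tr(K_{j'}K_j)\leq\La^{-27}$. Finally, $P_j\leq\La^{12}K_j$ and $P_{j'}\leq\La^{12}K_{j'}$.
\end{proof}

\begin{proof}[\textsc{Proof of Proposition \ref{branch}}]
Let $P$ be the sum of the $P_j$ over the branching stages in one residue class modulo $250$, and put $e=\tr P=\sum e_j$. There are at most $\La^{1/2}$ summands. By Lemma \ref{orth},
\[
e^2\leq n\tr(P^2)\leq n(e+1).
\]
So $e\leq n+1$. Now sum over the residue classes and apply Lemma \ref{rank}.
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{C} and of Corollary \ref{B}}\label{s6}

\begin{proof}[\textsc{Proof of Theorem \ref{C}}]
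Multiply distances by $\La/\delta$ and $f$ by $(\La/\delta)^2$. Then the assumptions of Section \ref{s1} hold. By \eqref{tail}, every function $F$ of Section \ref{s3} is as close to $f$ as required. In particular, its critical points lie in the $N$ given balls. By volume comparison we may take $N_*\leq\La^{2n}N$.

The function $F$ is affine in the weights of the coordinate terms, and the gradients of these terms span every tangent space. By Sard's theorem, $F$ is almost surely a Morse function. It therefore suffices to bound its expected number of critical points by $\La^{Cn}N_*$. The lists are independent of $F$, and each point is good with probability at least $1/2$. So it suffices to prove such a bound for the expected number $\mathcal N$ of good critical points, for any fixed choice of lists.

\emph{Change of variables.} Fix $\x$. Divide the configurations with these samples into countably many Borel sets. On each set we require the selected terms and their integers to be constant, and $q$ to vary by at most $2r_{J+2}$.

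Consider one such set, and fix the unselected weights. By Lemma \ref{minty}, the map $(\theta,q)\mapsto\theta'$ is then injective. Moreover, $\theta$ is a $2$-Lipschitz function of $\theta'$, for one and the same Euclidean norm on a space of dimension at most $444n$. The area formula for Lipschitz maps \cite[\S3.2]{Fe} and Fubini's theorem give
\begin{equation}\label{area}
\mathcal N\leq2^{444n}\sup_{\theta'}\int\sum_{(\theta,q)}\pi(\x\mid\theta)\,d\x.
\end{equation}
The sum runs over the configurations $(\theta,\x,q)$ with shifted weights $\theta'$.

\emph{The mass of a class.} Fix $\theta'$ and form the tree of Section \ref{s4}. Define the \emph{mass} of a class to be
\[
\int\sum_{(\theta,q)}\prod_U\pi_U.
\]
Here $U$ runs over the cells whose samples have not yet been fixed, the integral is over these samples, and the sum is over the members of the class. The integral in \eqref{area} is the total mass of the $N_*$ initial classes.

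A final class has mass at most $1$. Indeed, $\theta$ and $q$ are constant on it by Lemma \ref{minty}, and the $\pi_U$ can be integrated out in order of decreasing level.

We now compare the mass of a class with the masses of its pieces in each step of stage $j$. Only suprema over pieces occur, so the choices made in the tree need not be measurable.

In step (i), choose any member $\tilde\gamma$ of the class. By Lemma \ref{stable} and \eqref{sigma}, the measures from which any other member draws the samples in question are at most $\exp(\La^{-39})$ times those of $\tilde\gamma$. There are at most $\La^{27}$ such samples, in at most $\La^{1/2}$ cells. The conditioning on \eqref{rep} costs a factor of at most $(1-\La^{-3})^{-1}$ per cell. So the product of the corresponding $\pi_U$ is at most $1+\La^{-1}$ times one fixed probability density. Hence
\[
\text{mass}\leq(1+\La^{-1})\sup\,(\text{mass of a piece}).
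\]

In step (ii), at most $\La^{302}$ terms of relevant cells can be selected. For each of them $g_\alpha(q)$ varies by at most $6r_j$ over the members that select it, so $k_\alpha$ takes at most $\La^{151}$ values. Thus there are at most $\La^{453t}$ pieces in which exactly $t$ terms of amplitude $r_j$ are selected. Summing over $t$ gives
\[
\text{mass}\leq(1+\La^{-1})\sup\,\big(\La^{455t}\cdot\text{mass of a piece}\big).
\]

In step (iii), the mass is at most $N_j$ times the largest mass of a piece.

Steps (i) and (ii) do nothing, and need no factor, unless there is a relevant cell of the appropriate level. So along any branch the factor $1+\La^{-1}$ is needed at most $3\La^{1/2}$ times, and the product of these factors is at most $2$. The numbers $t$ add up to at most $444n$. For $j<62$ we have $N_j\leq(4\La)^n$, and Proposition \ref{branch} bounds the product of the other $N_j$. By backward induction, an initial class has mass at most
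\[
2\,\La^{455\cdot444n}\,(4\La)^{62n}\,\La^{1500(n+1)}.
\]
Since $\La=(C_0n)^{10}$ and $n\geq2$, the theorem follows from \eqref{area}.
\end{proof}

\begin{proof}[\textsc{Proof of Theorem \ref{A}}]
By the Bishop--Gromov inequality, $M$ is covered by at most $C^ne^{(n-1)D}$ unit balls. Apply Theorem \ref{C} with $f=0$ and $\delta=1$.
\end{proof}

\begin{proof}[\textsc{Proof of Corollary \ref{B}}]
After rescaling, $M$ has a metric with $\sec\geq-1$ and diameter at most $1$. By Theorem \ref{A} it has a handle decomposition with at most $n^{Cn}$ handles, and so the homotopy type of a CW complex with that many cells. The remaining assertions follow.
\end{proof}

\begin{rem}
Theorem \ref{C} also controls the sublevel sets of $f$ itself. The inclusion $\{f\leq a\}\subset\{f\leq a+2\delta^2\}$ factors through $\{F\leq a+\delta^2\}$. So it factors, up to homotopy, through a complex with at most $n^{Cn}N$ cells.
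\end{rem}

Our estimates separate directions only up to a precision that is polynomial in $n$, and we pay for this precision once in each dimension. This is the source of the factor $\log n$ in the exponent. We leave open whether it can be removed.

\begin{ques*}
Does every nonnegatively curved $n$-manifold carry a Morse function with at most $C^n$ critical points?
\end{ques*}

\begin{thebibliography}{99}

\bibitem{Ab} U.~Abresch, \emph{Lower curvature bounds, Toponogov's theorem, and bounded topology. II}, Ann. Sci. \'Ecole Norm. Sup. (4) 20 (1987), 475--502.

\bibitem{AS} N.~Alon and J.~Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem{AK} M.~Amann and L.~Kennard, \emph{Positive curvature and rational ellipticity}, Algebr. Geom. Topol. 15 (2015).

\bibitem{CKR} G.~Calinescu, H.~Karloff and Y.~Rabani, \emph{Approximation algorithms for the $0$-extension problem}, SIAM J. Comput. 34 (2005).

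\bibitem{DHK} V.~Dani, T.~Hayes and S.~Kakade, \emph{Stochastic linear optimization under bandit feedback}, Proc. COLT 2008.

\bibitem{DG} L.~Danzer and B.~Gr\"unbaum, \emph{\"Uber zwei Probleme bez\"uglich konvexer K\"orper von P.~Erd\H{o}s und von V.~L.~Klee}, Math. Z. 79 (1962), 95--99.

\bibitem{Fe} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{FHT} Y.~F\'elix, S.~Halperin and J.-C.~Thomas, \emph{Rational homotopy theory}, Springer, 2001.

\bibitem{GW} R.~E.~Greene and H.~Wu, \emph{$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ecole Norm. Sup. (4) 12 (1979), 47--84.

\bibitem{Gr} M.~Gromov, \emph{Curvature, diameter and Betti numbers}, Comment. Math. Helv. 56 (1981), 179--195.

\bibitem{GFL} S.~Guo, E.~X.~Fang and J.~Lu, \emph{A metric with positive sectional curvature on $S^3\times S^3$}, arXiv:2609.11980.

\bibitem{GKL} A.~Gupta, R.~Krauthgamer and J.~R.~Lee, \emph{Bounded geometries, fractals, and low-distortion embeddings}, Proc. FOCS 2003.

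\bibitem{Hu} D.~Hug, \emph{On the mean number of normals through a point in the interior of a convex body}, Geom. Dedicata 55 (1995).

\bibitem{Le} N.~Lebedeva, \emph{Alexandrov spaces with maximal number of extremal points}, Geom. Topol. 19 (2015).

\bibitem{LP} X.~Li and P.~Petersen, \emph{Positive sectional curvature on $S^2\times S^2$ with a prescribed submersion}, arXiv:2612.08424.

\bibitem{MTW} F.~Manin, B.~Tshishiku and S.~Weinberger, \emph{Morse complexity of homology classes}, arXiv:2607.20259.

\bibitem{MT} F.~McSherry and K.~Talwar, \emph{Mechanism design via differential privacy}, Proc. FOCS 2007.

\bibitem{Mi} G.~J.~Minty, \emph{Monotone (nonlinear) operators in Hilbert space}, Duke Math. J. 29 (1962), 341--346.

\bibitem{Sm} S.~Smale, \emph{On the structure of manifolds}, Amer. J. Math. 84 (1962), 387--399.

\bibitem{We} M.~Weiss, \emph{Curvature and finite domination}, Proc. Amer. Math. Soc. 124 (1996), 615--622.

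\bibitem{Wi} B.~Wilking, \emph{Nonnegatively and positively curved manifolds}, Surv. Differ. Geom. 11 (2007); arXiv:0707.3091.

\end{thebibliography}

\end{document}
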